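\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Int}{Int}
\newcommand{\define}[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Eliminating Higher-Multiplicity Intersections\\ without the Whitney Trick}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A map of a simplicial complex to $\R^d$ is an \emph{almost $r$-embedding} if no point is covered by $r$ pairwise disjoint simplices. Avvakumov, Mabillard, Skopenkov and Wagner proved that the topological Tverberg conjecture fails when $r$ is not a prime power and $d\ge2r+1$. We give a short direct proof, which covers a larger range: \emph{the $(d+1)(r-1)$-simplex is almost $r$-embeddable in $\R^d$ whenever $r$ is not a prime power and $d\ge r$.} In particular, the conjecture fails in $\R^6$.

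We also give a short proof, in full generality, of the criterion from which they derived their counterexamples: \emph{for $k\ge2$ and $k+r\ge5$, a $k(r-1)$-complex is almost $r$-embeddable in $\R^{kr}$ as soon as it has a generic map to $\R^{kr}$ under which any $r$ pairwise disjoint simplices have intersection number zero.}

Neither proof uses Whitney disks or equivariant obstruction theory. The main tools are the Hurewicz theorem, Alexander duality and the Hopf degree theorem.
\end{abstract}

\tableofcontents

\section{Main results}

\subsection{Almost $r$-embeddings and the topological Tverberg conjecture}\label{s:main}

Fix an integer $r\ge2$ and put $[r]:=\{1,\dots,r\}$. All complexes below are finite and simplicial, all maps are continuous, and $\Delta^N$ is the $N$-dimensional simplex. A \define{global $r$-fold point} of a map $f\colon K\to\R^d$ is a common point of the images of $r$ pairwise disjoint simplices of the complex $K$. A map without such points is an \define{almost $r$-embedding}.

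According to the \emph{topological Tverberg conjecture}, every map $\Delta^{(d+1)(r-1)}\to\R^d$ has a global $r$-fold point. This is true when $r$ is a prime \cite{BB,BSS} or a prime power \cite{Oz,Vo}. For all other $r$, counterexamples with $d\ge3r+1$ were obtained in \cite{Fr,BFZ} by combining a theorem of \"Ozaydin \cite{Oz}, the $r$-fold Whitney trick of Mabillard and Wagner \cite{MW}, and a lemma of Gromov \cite{Gr} and Blagojevi\'c--Frick--Ziegler \cite{BFZ14}. Mabillard and Wagner reached $d\ge3r$ with a fibrewise version of their trick. Avvakumov, Mabillard, Skopenkov and Wagner then reached $d\ge2r+1$ \cite[Theorem~1.1]{AMSW}. See \cite{Sk} for a survey.

We give a simpler proof of the latter theorem. The same proof covers the range $r\le d\le2r$, which to our knowledge is new.

\begin{Theorem}\label{t:tve}
The $35$-dimensional simplex is almost $6$-embeddable in $\R^6$.

In general, $\Delta^{(d+1)(r-1)}$ is almost $r$-embeddable in $\R^d$ whenever $r$ is not a prime power and $d\ge r$.
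\end{Theorem}

The counterexamples of \cite{AMSW} rest on an algebraic criterion that applies to arbitrary complexes. We do not need it for Theorem~\ref{t:tve}, but it too has a short proof.

Let $K$ be a complex of dimension $n=k(r-1)$, and let $f\colon K\to\R^{kr}$ be a piecewise linear (PL) map in general position. We use the following properties of such a map. It has finitely many global $r$-fold points. Each of them has exactly $r$ preimages, which are interior to $n$-simplices. Near these preimages $f$ is an affine embedding, and $\R^{kr}$ is the direct sum of the normal spaces of the resulting $r$ flat \emph{sheets}.

Orient the $n$-simplices, and hence the normal spaces of the sheets. For pairwise disjoint $\sigma_1,\dots,\sigma_r$, the \define{sign} of a point of $f\sigma_1\cap\dots\cap f\sigma_r$ is the sign of the determinant formed by positive bases of the $r$ normal spaces, taken in this order. The map $f$ is a \define{$\Z$-almost $r$-embedding} if these signs add up to zero for every such $\sigma_1,\dots,\sigma_r$.

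\begin{Theorem}[{\cite[Theorem~1.5]{AMSW}}]\label{t:crit}
Let $k\ge2$ and $k+r\ge5$. Every $k(r-1)$-dimensional complex that has a $\Z$-almost $r$-embedding in $\R^{kr}$ also has an almost $r$-embedding in $\R^{kr}$.
\end{Theorem}

For $r=2$ this goes back to van Kampen, Shapiro and Wu, and for $k\ge3$ it is due to Mabillard and Wagner \cite{MW}. For $k=r=2$ the conclusion is false \cite[Theorem~1.6]{AMSW}.

The simplest earlier proof of Theorem~\ref{t:crit} known to us is that of \cite[\S2.1]{AMSW}. The survey \cite{Sk} follows it in codimension~3, and the recent paper \cite{BFS} adapts it to simplices of unequal dimensions; see also \cite{Me} for $r=3$. To cancel two $r$-fold points, that proof joins them inside the double intersection, then inside the triple intersection, and so on. Each stage takes a Whitney disk and two ambient surgeries. To pass from the criterion to the counterexamples one needs, in addition, $r$-fold finger moves, equivariant obstruction theory and \"Ozaydin's theorem.

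None of these results is used here. Our two proofs are independent of each other, except that both use the elementary Complement Lemma~\ref{l:compl}. The ideas that we borrow are listed in Remark~\ref{r:credit}.

\subsection{Ideas of the proof of Theorem~\ref{t:tve}: the Height Lemma}\label{s:height}

Following the \emph{prismatic maps} of \cite[\S5]{MW}, we project $\Delta^{r^2-1}$ linearly onto an $(r-1)$-simplex $\Delta$, and then look for the remaining coordinate, the height. Only $r^r$ faces turn out to matter, and each of them is mapped onto the graph of a function on $\Delta$. The new step is to regard all these functions together as \emph{one} map from $\Delta$ to a Euclidean space. This map has to avoid certain linear subspaces, and the Hurewicz theorem tells us when that can be done.

A \define{word} of length $m$ is an element of $[r]^m$. A \define{packing} is a set of $r$ words of the same length, any two of which differ in every position. Thus in each position a packing uses every letter exactly once. Put
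\[
Y(m):=\{v\colon[r]^m\to\R \mid v\text{ is non-constant on every packing}\},\qquad Y:=Y(r).
\]
For $i\in[r]$ let $Y_i\subset Y$ consist of the functions that do not depend on the $i$-th letter. Let
\[
\Delta:=\{t\in\R^r\mid t_1,\dots,t_r\ge0,\ t_1+\dots+t_r=1\},\qquad F_i:=\{t\in\Delta\mid t_i=0\}.
\]

\begin{Lemma}[Height]\label{l:height}
If $r$ is not a prime power, then there is a map $G\colon\Delta\to Y$ such that $G(F_i)\subset Y_i$ for every $i\in[r]$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{t:tve} assuming the Height Lemma~\ref{l:height}]
First let $d=r$, so that $(d+1)(r-1)=r^2-1$. View $\Delta^{r^2-1}$ as the set of non-negative $r\times r$ matrices whose entries add up to~$1$. Let $p\colon\Delta^{r^2-1}\to\Delta$ send a matrix to its vector of row sums.

For $t\in\Delta$ and $s\in[r]^r$, let $x(t,s)$ be the matrix with $t_i$ in place $(i,s_i)$ for each $i$, and zeros elsewhere. This matrix determines $t$, and it determines $s_i$ whenever $t_i>0$. The number $G(t)(s)$ does not depend on the other letters of $s$, because $G(F_i)\subset Y_i$. Hence
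\[
g(x(t,s)):=G(t)(s)
\]
is a well-defined function on the compact set of all matrices $x(t,s)$. It is continuous, since this set is a quotient of $\Delta\times[r]^r$. Extend it to a map $g\colon\Delta^{r^2-1}\to\R$ by the Tietze theorem. We claim that
\[
(p,g)\colon\Delta^{r^2-1}\to\Delta\times\R
\]
is an almost $r$-embedding. Here $\Delta\times\R$ is regarded as a subset of $\R^{r-1}\times\R$.

Suppose that matrices $x^1,\dots,x^r$ lie in pairwise disjoint faces, so that they have pairwise disjoint supports, and that $p(x^1)=\dots=p(x^r)=t$. If $t_i>0$, then each of the $r$ matrices has a non-zero entry in one of the $r$ places of row $i$. So $x^j$ has exactly one such entry, say in column $s^j_i$, and $s^1_i,\dots,s^r_i$ are distinct. If $t_i=0$, put $s^j_i:=j$. Then $\{s^1,\dots,s^r\}$ is a packing and $x^j=x(t,s^j)$. Since $G(t)\in Y$, the numbers $g(x^j)=G(t)(s^j)$ are not all equal. This proves the claim.

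The step from $d$ to $d+1$ is well known \cite{Lo}. Given an almost $r$-embedding $f\colon\Delta^N\to\R^d$, map $\Delta^{N+r-1}=\Delta^N*\Delta^{r-2}$ to $\R^{d+1}$ by
$\lambda x+(1-\lambda)y\mapsto(\lambda f(x),\lambda)$.
Among any $r$ pairwise disjoint faces, one misses the $r-1$ vertices of $\Delta^{r-2}$. So a global $r$-fold point of the new map would have $\lambda=1$, and would give a global $r$-fold point of $f$.
\end{proof}

\subsection{Ideas of the proof of Theorem~\ref{t:crit}: the Membrane and Disk Lemmas}\label{s:membr}

We remove the $r$-fold points without asking the simplices to remain disks. This is easy if the sheets are described by equations: an $r$-fold point is a solution of $kr$ equations in $kr$ unknowns, and solutions of opposite signs cancel by the Hopf theorem. Afterwards we restore the disks, one at a time, by the Hurewicz theorem.

Let $K$ be an $n$-complex. A \define{membrane model} of $K$ is a polyhedron $M$ obtained from $K$ by replacing each $n$-simplex $\sigma$ with a compact orientable PL $n$-manifold $M_\sigma$, possibly disconnected, whose boundary is $\partial\sigma$. For simplices of smaller dimension put $M_\sigma:=\sigma$. If $\sigma$ and $\tau$ are disjoint, then so are $M_\sigma$ and $M_\tau$. A map $f\colon M\to\R^d$ is \define{separating} if
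\[
fM_{\sigma_1}\cap\dots\cap fM_{\sigma_r}=\emptyset
\quad\text{for all pairwise disjoint simplices }\sigma_1,\dots,\sigma_r\text{ of }K.
\]
In the next two lemmas $K$ is a complex of dimension $n=k(r-1)$, and $d=kr$.

\begin{Lemma}[Membrane]\label{l:membr}
If $k\ge2$ and $K$ has a $\Z$-almost $r$-embedding in $\R^d$, then some membrane model of $K$ has a separating map to $\R^d$.
\end{Lemma}

\begin{Lemma}[Disk]\label{l:disk}
If $n\ge3$ and some membrane model of $K$ has a separating map to $\R^d$, then $K$ has an almost $r$-embedding in $\R^d$.
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{t:crit} assuming Lemmas~\ref{l:membr} and~\ref{l:disk}]
The inequalities $k,r\ge2$ and $k+r\ge5$ give $k(r-1)\ge3$. So the two lemmas apply one after the other.
\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{Classical tools and the Complement Lemma}

Homology and cohomology have integer coefficients. Besides the basic facts of PL and smooth topology (approximation, general position, transversality, regular neighborhoods and triangulation \cite{RS,Hi,Mu66}), we use three classical theorems.

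\begin{itemize}
\item \emph{Hurewicz} \cite[Theorem~4.32]{Ha}. If $q\ge2$ and a space $W$ is $(q-1)$-connected, then $\alpha\mapsto\alpha_*[S^q]$ is a bijection from the set of homotopy classes of maps $S^q\to W$ to $H_q(W)$.
\item \emph{Alexander duality} \cite[\S72]{Mu84}. For non-empty proper subpolyhedra $A\subset S^m$ there are isomorphisms $\widetilde H_{q}(S^m\setminus A)\cong\widetilde H^{m-q-1}(A)$, natural with respect to inclusions.
\item \emph{Hopf} \cite[Corollary~4.25]{Ha}. For $q\ge1$, a map $S^q\to S^q$ of degree zero is null-homotopic.
\end{itemize}

\begin{Lemma}[Complement]\label{l:compl}
Let $n\ge3$, and let $X\subset\R^m$ be a finite union of closed convex polyhedra, possibly unbounded, of codimension at least $n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Homotopy classes of maps $\alpha\colon S^{n-1}\to\R^m\setminus X$ correspond bijectively to elements of $H_{n-1}(\R^m\setminus X)$, via $\alpha\mapsto\alpha_*[S^{n-1}]$.
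\item Suppose that $X$ is a union of linear subspaces $L_1,\dots,L_l$ of codimension $n$, any two of which intersect in codimension at least $n+2$. Then the inclusions induce an isomorphism
\[
H_{n-1}(\R^m\setminus X)\to\bigoplus_{j}H_{n-1}(\R^m\setminus L_j)\cong\Z^l.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) A generic disk of dimension at most $n-1$ misses $X$. So $\R^m\setminus X$ is $(n-2)$-connected, and the Hurewicz theorem applies.

(b) The sets $A_j:=L_j\cup\{\infty\}\subset S^m$ are spheres of dimension $q:=m-n$. Triangulate their union so that they are subcomplexes. By hypothesis no simplex of dimension $q$ or $q-1$ lies in two of them. Hence the restriction $H^q(\bigcup_jA_j)\to\bigoplus_jH^q(A_j)$ is an isomorphism. Now apply Alexander duality.
\end{proof}

\subsection{Proof of the Height Lemma~\ref{l:height}}

In this subsection $r$ is not a prime power, so $r\ge6$. Let $S$ be the oriented $(r-2)$-sphere of unit vectors in $\R^r$ whose coordinates add up to zero. For a non-constant vector $v\in\R^r$, let $\nu(v)\in S$ be obtained by subtracting the mean from all coordinates and normalizing. Fix an ordering of every packing $T\subset[r]^m$, and define
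\[
\varphi_T\colon Y(m)\to S\quad\text{by}\quad\varphi_T(v):=\nu(v|_T).
\]

\begin{Lemma}[Degree]\label{l:deg}
A map $\alpha\colon S^{r-2}\to Y(m)$ is determined up to homotopy by the integers $\deg(\varphi_T\alpha)$, one for each packing $T\subset[r]^m$. These integers can be prescribed arbitrarily.
\end{Lemma}

\begin{proof}
The functions $[r]^m\to\R$ that are constant on $T$ form a linear subspace $L_T$ of codimension $r-1$. The formula for $\varphi_T$ gives a homotopy equivalence from the complement of $L_T$ to $S$. The set $Y(m)$ is the complement of $\bigcup_TL_T$.

Let $T\ne T'$ be packings. If they are disjoint, then $L_T\cap L_{T'}$ has codimension $2(r-1)\ge r+1$. If they meet, then it has codimension $|T\cup T'|-1$. This is again at least $r+1$: any $r-1$ words of a packing determine the remaining one, so $|T\cap T'|\le r-2$. Thus both parts of the Complement Lemma~\ref{l:compl} apply with $n=r-1$.
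\end{proof}

We shall compute degrees by counting preimages of a symmetric set of points of total weight~$1$.

The numbers $\binom rj$, $0<j<r$, have no common prime divisor. Indeed, given a prime $p$, write $r=p^eb$ with $p\nmid b$. Then $b>1$, and the congruence $(1+z)^r\equiv(1+z^{p^e})^b$ shows that $\binom r{p^e}\equiv b\not\equiv0\pmod p$. So there are integers $c_1,\dots,c_{r-1}$ with
\begin{equation}\label{e:one}
\sum_{j=1}^{r-1}c_j\binom rj=1.
\end{equation}

Let $J$ range over the non-empty proper subsets of $[r]$. Denote by $\one_J\in\R^r$ the indicator vector of $J$, and put $u_J:=\nu(\one_J)$. Let $D$ be an oriented $(r-2)$-dimensional disk or sphere, and let $\psi\colon D\to S$ be a map such that $\psi(\partial D)$ contains no $u_J$. Define the \define{weighted degree}
\[
w(\psi):=\sum_Jc_{|J|}\deg(\psi,u_J).
\]
Here $\deg(\psi,u)$ is the algebraic number of preimages of $u$, that is, the image of the fundamental class of $(D,\partial D)$ in $H_{r-2}(S,S\setminus\{u\})=\Z$. Like each of its terms, $w$ is additive. Moreover:
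\begin{enumerate}[label=(\roman*)]
\item If $D$ is a sphere, then $w(\psi)=\deg\psi$. This follows from \eqref{e:one}.
\item If $\pi\colon S\to S$ is a permutation of coordinates, then $w(\pi\psi)=\pm w(\psi)$. Indeed, $\pi$ is a homeomorphism that permutes the points $u_J$ and preserves their weights.
\end{enumerate}

\begin{proof}[Proof of the Height Lemma~\ref{l:height}]
Orient the facets $F_i$ as parts of the sphere $\partial\Delta$. Deleting the $i$-th letter turns a packing $T\subset[r]^r$ into a packing $T_i\subset[r]^{r-1}$, and every packing in $[r]^{r-1}$ arises in this way. So $Y_i$ is identified with $Y(r-1)$. On $Y_i$ the maps $\varphi_T$ and $\varphi_{T_i}$ differ by a permutation of coordinates.

\smallskip
\emph{Step 1. A generic linear map.}
For a real $r\times r$ matrix $a$ and $t\in\Delta$, define a function $G_0(t)$ on $[r]^r$ by
\[
G_0(t)(s):=\sum_it_ia_{i,s_i}.
\]
If $t\in F_i$, this does not depend on $s_i$. For a packing $T$ we have $G_0(t)|_T=\sum_it_ia_i^T$, where $a_i^T\in\R^r$ is the $i$-th row of $a$ with its entries permuted. Put $\one:=(1,\dots,1)$. Choose $a$ so that, for all $T$ and $J$,
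\begin{itemize}
\item any $r-1$ of the vectors $a_1^T,\dots,a_r^T$, together with $\one$, form a basis of $\R^r$;
\item any $r-2$ of them, together with $\one$ and $\one_J$, form a basis of $\R^r$.
\end{itemize}
This only requires $a$ to avoid the zeros of finitely many non-zero polynomials. By the first condition, $G_0(F_i)\subset Y_i$. By the second, $\varphi_TG_0(\partial F_i)$ contains no $u_J$. So $w(\varphi_PG_0|_{F_i})$ is defined for every $i$ and every packing $P\subset[r]^{r-1}$.

\smallskip
\emph{Step 2. Correction on the facets.}
By the Degree Lemma~\ref{l:deg}, for each $i$ there is a map $\alpha_i\colon S^{r-2}\to Y_i$ such that
\[
\deg(\varphi_P\alpha_i)=-w(\varphi_PG_0|_{F_i})\quad\text{for every packing }P\subset[r]^{r-1}.
\]
Since $Y_i$ is path-connected, we may assume that $\alpha_i$ sends the base point to the $G_0$-image of the center of $F_i$. Define $G$ on $F_i$ as the composition
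\[
F_i\longrightarrow F_i\vee S^{r-2}\xrightarrow{\ G_0\vee\alpha_i\ }Y_i.
\]
The first map pinches off a sphere at the center, preserves orientations, and is the identity on $\partial F_i$. Since $G=G_0$ on every $\partial F_i$, we obtain a map $G\colon\partial\Delta\to Y$. By additivity and (i),
\begin{equation}\label{e:zero}
w(\varphi_PG|_{F_i})=0\quad\text{for all }i\text{ and }P.
\end{equation}

\emph{Step 3. Extension to the interior.}
For every packing $T\subset[r]^r$, properties (i), (ii) and \eqref{e:zero} give
\[
\deg(\varphi_TG)=\sum_iw(\varphi_TG|_{F_i})=\sum_i\pm\,w(\varphi_{T_i}G|_{F_i})=0.
\]
By the Degree Lemma~\ref{l:deg}, the map $G\colon\partial\Delta\to Y$ is null-homotopic. So it extends over $\Delta$.
\end{proof}

This completes the proof of Theorem~\ref{t:tve}.

\subsection{Proof of the Membrane and Disk Lemmas~\ref{l:membr} and~\ref{l:disk}}

\begin{proof}[Proof of the Membrane Lemma~\ref{l:membr}]
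Let $f\colon K\to\R^d$ be a $\Z$-almost $r$-embedding. Consider the non-empty sets $Z=f\sigma_1\cap\dots\cap f\sigma_r$, where $\{\sigma_1,\dots,\sigma_r\}$ runs over the unordered $r$-tuples of pairwise disjoint simplices. These sets are finite, and those of different tuples are disjoint.

Join the points of each $Z$ by a polygonal arc $\gamma_Z$, with one generic vertex between any two consecutive points of $Z$. A cone over $fK$ has dimension at most $n+1<d$, so $\gamma_Z\cap fK=Z$. Since $d\ge4$, the arcs are embedded and pairwise disjoint. We work in disjoint neighborhoods of these arcs. Fix one set $Z$, its simplices $\sigma_1,\dots,\sigma_r$ and its arc $\gamma$.

\smallskip
\emph{Step 1. Equations for the sheets.}
Let $U$ be a union of small disjoint closed round balls centered at the points of $Z$. Each ball meets $fK$ in its $r$ flat sheets only, and meets $\gamma$ in one or two radii. On the ball centered at $z$ define
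\[
g_i(y):=\bigl(\langle y-z,v_1\rangle,\dots,\langle y-z,v_k\rangle\bigr)\in\R^k,
\]
where $v_1,\dots,v_k$ is a positive basis of the normal space of $f\sigma_i$ at $z$. The zero set of $g_i$ in $U$ is $U\cap f\sigma_i$. The sign of the Jacobian of $g:=(g_1,\dots,g_r)$ at $z$ is, by definition, the sign of $z$.

Since $k\ge2$, the space $\R^k\setminus\{0\}$ is path-connected. So $g_i$ extends without zeros over $\gamma\setminus\Int U$. Extend it further to $\R^d$, and make it smooth by a perturbation that is fixed on $U$ and creates no new zeros on $\gamma$. Let $B$ be a regular neighborhood of $\gamma$, so thin that $B\setminus\Int U$ contains no point of $fK$ and no zero of any $g_i$. Then $B$ is a $d$-ball,
\[
B\cap g_i^{-1}(0)=B\cap f\sigma_i\subset\Int U\quad\text{for each }i,
\]
and $B$ misses the images of all simplices other than $\sigma_1,\dots,\sigma_r$.

\smallskip
\emph{Step 2. Equations without a common solution.}
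The zeros of $g\colon B\to\R^d$ are the points of $Z$, and their signs add up to zero. So $g/|g|\colon\partial B\to S^{d-1}$ has degree zero. By the Hopf theorem there is a map
\[
h=(h_1,\dots,h_r)\colon B\to(\R^k)^r\setminus\{0\}
\]
equal to $g$ near $\partial B$. Near $\partial B$ each $h_i$ is smooth and has $0$ as a regular value. After a small perturbation away from $\partial B$ this holds on all of $\Int B$, and $h$ still has no zeros.

Put $N_i:=h_i^{-1}(0)\cap\Int B$. This is a smooth $n$-manifold, and $h_i$ orients its normal spaces. Near $\partial B$ it coincides with $f\sigma_i$, orientation included. Since $h$ has no zeros,
\[
N_1\cap\dots\cap N_r=\emptyset.
\]

\emph{Step 3. The model.}
The map $f$ identifies $\sigma_i\cap f^{-1}(\Int B)$ with $g_i^{-1}(0)\cap\Int B$. Replace this part of $\sigma_i$ by $N_i$, and map $N_i$ to $\R^d$ by inclusion. Do so for every $i$ and every $Z$. Each $n$-simplex $\sigma$ becomes a compact oriented manifold $M_\sigma$, which is smooth in its interior and unchanged near $\partial\sigma$. By Whitehead's triangulation theorem \cite[\S10]{Mu66}, it has a PL structure extending that of $\partial\sigma$. We obtain a membrane model $M$ and a map $M\to\R^d$.

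Outside the balls $B$ the images have not changed, and $f$ has no global $r$-fold points there. The interior of the ball for $\sigma_1,\dots,\sigma_r$ meets only the images of $M_{\sigma_1},\dots,M_{\sigma_r}$. It meets them in $N_1,\dots,N_r$, which have no common point. So the map is separating.
\end{proof}

\begin{proof}[Proof of the Disk Lemma~\ref{l:disk}]
Let $f\colon M\to\R^d$ be separating, and let $\sigma$ be an $n$-simplex of $K$. It suffices to find a separating map of the model obtained from $M$ by putting $\sigma$ back in place of $M_\sigma$. Indeed, after doing this for each $n$-simplex in turn we have a separating map of $K$ itself, which is an almost $r$-embedding.

By compactness, all maps close enough to $f$ are separating. So we may assume that $f$ is linear on the simplices of a triangulation of $M$ in which every $M_\tau$ is a subcomplex, and that the images of the vertices are generic. Put
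\[
X:=\bigcup\,\bigl(fM_{\tau_1}\cap\dots\cap fM_{\tau_{r-1}}\bigr),
\]
where the union is over all $\tau_1,\dots,\tau_{r-1}$ such that $\sigma,\tau_1,\dots,\tau_{r-1}$ are pairwise disjoint. In each term the $r-1$ subcomplexes are pairwise disjoint, and their images have codimension at least $k$. By general position, $X$ has codimension at least $k(r-1)=n$.

Since $f$ is separating, $fM_\sigma$ misses $X$. The sphere $\partial\sigma$ bounds the compact orientable manifold $M_\sigma$, so $f|_{\partial\sigma}$ is null-homologous in $\R^d\setminus X$. By the Complement Lemma~\ref{l:compl}.a, it extends to a map $\sigma\to\R^d\setminus X$. Use this extension on $\sigma$, and keep $f$ elsewhere. The $r$-tuples that contain $\sigma$ have no common point because the extension misses $X$, and the other $r$-tuples are unaffected.
\end{proof}

This completes the proof of Theorem~\ref{t:crit}.

\section{Discussion and open problems}\label{s:disc}

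\begin{Remark}[Sources of the ideas]\label{r:credit}
\begin{enumerate}[label=(\alph*)]
\item The projection $p$, and the observation that only faces with at most one vertex in each row matter, are due to Mabillard and Wagner \cite[\S5]{MW}. Their fibres have dimension at least~$3$, and they remove $r$-fold points by a fibrewise Whitney trick. The Degree Lemma~\ref{l:deg} replaces that trick and allows one-dimensional fibres. Step~2 of the proof of the Height Lemma plays the role of their finger moves.

\item The weighted degree is an explicit form of the transfer argument behind \"Ozaydin's theorem \cite{Oz}. Orbits of size $\binom rj$, combined by means of \eqref{e:one}, were used by Avvakumov and Karasev \cite{AK} and in \cite{AKS} to construct equivariant maps of degree zero.

\item The Complement Lemma~\ref{l:compl} is standard. Its part (b) is a simple case of the Goresky--MacPherson description of the homology of arrangement complements \cite{GM}. In \cite[Lemma~2.1.b]{AMSW} the Hurewicz theorem and Alexander duality are applied to the complement of one embedded disk, which is produced by the preceding surgeries. In the Disk Lemma we apply the Hurewicz theorem to the complement of the whole set $X$. We need not know the homology of this complement, since the membrane supplies the null-homology.

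\item Describing submanifolds by equations is the classical Pontryagin construction. For three curves in the plane, the relation between their triple-point invariant and the degree of a system of equations is discussed by Mostovoy \cite[\S6]{Mo}. Separating maps of membrane models are akin to the homological almost-embeddings of \cite{GPPTW}, which serve there to prove non-embeddability results.
\end{enumerate}
\end{Remark}

\begin{Remark}
\begin{enumerate}[label=(\alph*)]
\item The graphs in \S\ref{s:height} have codimension~$1$. In this codimension, $r\ge3$ singular disks with intersection number zero cannot always be separated with their boundaries fixed \cite[Theorem~1.10]{AMSW}. That result concerns arbitrary disks, whereas ours are graphs over a common simplex. For such graphs the Degree Lemma~\ref{l:deg} shows that the degrees are the only obstructions.

\item A join of almost $r$-embeddings is an almost $r$-embedding; see \cite{BFZ} and \cite[\S1.2]{Sk}. Let $r$ not be a prime power, and write $d+1=q(r+1)+e$ with $0\le e\le r$. Join $q$ copies of our map $\Delta^{r^2-1}\to\R^r$ and $e$ copies of the constant map $\Delta^{r-2}\to\R^0$. The result is an almost $r$-embedding $\Delta^N\to\R^d$ with
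\[
N=qr^2+e(r-1)-1\ >\ (d+1)r-r\Bigl\lceil\frac{d+2}{r+1}\Bigr\rceil-2.
\]
The right-hand side is the dimension of the simplex in the stronger counterexamples of \cite{AKS}. So those counterexamples to the topological Tverberg conjecture also follow from Theorem~\ref{t:tve}.
\end{enumerate}
\end{Remark}

\begin{Remark}[Open problems]
\begin{enumerate}[label=(\alph*)]
\item Does the topological Tverberg conjecture hold when $r$ is not a prime power and $2\le d<r$? In this range the simplex has more than $dr$ vertices. If they are arranged in $d$ rows, some row has more than $r$ of them, and the reduction of \S\ref{s:height} no longer applies.

\item It is asked in \cite[\S3]{AMSW} whether Theorem~\ref{t:crit} extends to $k=1$ for large $r$. The Disk Lemma~\ref{l:disk} covers $k=1$ when $r\ge4$. So for such $r$ the question is equivalent to asking whether the Membrane Lemma~\ref{l:membr} holds for $k=1$.
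\end{enumerate}
\end{Remark}

\end{document}
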